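\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Cut}{Cut}
\DeclareMathOperator{\Prob}{Prob}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{coro}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem*{theoa}{Theorem A}
\newtheorem*{theob}{Theorem B}
\newtheorem*{theoc}{Theorem C}

\title{On periodic groups of homeomorphisms of the 2-dimensional sphere containing an orientation-reversing element}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a finitely generated periodic group of homeomorphisms of the 2-dimensional sphere is finite as soon as one of its elements reverses the orientation. Nothing is assumed about the orders of the elements, their regularity, or invariant measures. For orientation-preserving groups, we show that finiteness is equivalent to the existence of an orientation-reversing homeomorphism that sends every point outside its orbit.
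\end{abstract}

\section{Introduction}

A group is \emph{periodic} if each of its elements has finite order. The Burnside problem asks whether a finitely generated periodic group must be finite. The answer is positive for groups of complex matrices, by Schur (see \cite{schur}), and negative for abstract groups, by Golod (see \cite{golod}). For homeomorphisms of the circle, a positive answer follows from H\"older's theorem. For homeomorphisms of the 2-dimensional sphere $\s^2$, the problem is a case of a question attributed to Ghys and Farb (see \cite{hkr}), and it was recently restated as a conjecture by Seo (see \cite{seo}).

Several partial results are known for the sphere. Guelman and Liousse \cite{gl} treated groups with a finite orbit, assuming class $C^1$ when the orbit has fewer than three points. Hurtado, Kocsard and Rodr\'iguez Hertz \cite{hkr} treated groups of area-preserving $C^\infty$ diffeomorphisms whose orders are uniformly bounded. The closest result to ours is the main theorem of Conejeros \cite{con}: a finitely generated group of homeomorphisms of $\s^2$ is finite if the orders of its elements are powers of $2$ and are uniformly bounded. We remove both hypotheses for all groups that do not preserve the orientation.

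\begin{theoa}
Let $G$ be a finitely generated periodic group of homeomorphisms of $\s^2$. Suppose that some element of $G$ reverses the orientation. Then $G$ is finite, and hence conjugate to a subgroup of $O(3)$.
\end{theoa}

We deduce this from a criterion for orientation-preserving groups. Given continuous maps $b,f:\s^2\to\s^2$, we say that $b$ \emph{avoids} $f$ if $b(x)\neq f(x)$ for every $x$. We say that $b$ avoids a set of maps if it avoids each of them.

\begin{theob}
Let $G$ be a finitely generated periodic group of orientation-preserving homeomorphisms of $\s^2$. The following are equivalent:
\begin{enumerate}
\item[(1)] $G$ is finite;
\item[(2)] some orientation-reversing homeomorphism avoids $G$;
\item[(3)] every finite subset of $G$ is avoided by some orientation-reversing homeomorphism.
\end{enumerate}
\end{theob}

The homeomorphisms in (2) and (3) need not be periodic or normalize $G$. For instance, $G$ is finite if none of its elements sends a point to its antipode. We have not been able to verify (3) for an arbitrary $G$. Thus the orientation-preserving case of the Burnside problem is not settled here, and we do not recover that case of the theorem of Conejeros.

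Under condition (3), we divide a double cover of $G$ into two halves, which behave like complementary hemispheres of $SU(2)$. The last step is then a statement about abstract groups. A \emph{wall} of a group $\Gamma$ is a function $w:\Gamma\to\{\pm1\}$. The group acts on its walls by $(\gamma w)(x)=w(\gamma^{-1}x)$. Walls $w_1,\dots,w_k$ are \emph{independent} if the map $(w_1,\dots,w_k):\Gamma\to\{\pm1\}^k$ is onto. A sequence of signs indexed by $\Z$ is \emph{$n$-alternating} if it consists of alternating blocks of exactly $n$ plus signs and exactly $n$ minus signs.

\begin{theoc}
Let $\Gamma$ be a finitely generated group and $\Omega$ a nonempty $\Gamma$-invariant set of walls. Suppose that:
\begin{enumerate}
\item[(i)] every element of $\Gamma$ is a power of an element $c$, of some even order $2n$, such that $(w(c^jx))_{j\in\Z}$ is $n$-alternating for all $w\in\Omega$ and $x\in\Gamma$;
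\item[(ii)] for some $k$, no $k$ walls of $\Omega$ are independent.
\end{enumerate}
Then $\Gamma$ is finite.
\end{theoc}

The proof of Theorem C is modelled on the alternative between invariant measures and local contraction for groups acting on the circle (see \cite{mar,dkn,mal}). Related results for systems with bounded independence are the generic compact domination theorem of Simon \cite{simon} and the structure theorem of Glasner \cite{glasner}. On the sphere, condition (i) comes from a maximum principle. Condition (ii) comes from a twisted intersection form on an open subset of $\s^2\times\s^2$. Intersection forms of covers were used by Ruberman and Starkston \cite{rs} to constrain arrangements of spheres in $4$-manifolds.

\section{Preliminary results}

We identify $\s^2$ with $\C\cup\{\infty\}$, and we write $R_t(z)=e^{2\pi it}z$.

\subsection{Finite groups of homeomorphisms of $\s^2$}

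We use the following theorem of Ker\'ekj\'art\'o (see \cite{ck,kolev}).

\begin{prop}\label{kerek}
Every finite group of homeomorphisms of $\s^2$ is topologically conjugate to a subgroup of $O(3)$.
\end{prop}

In particular, an orientation-preserving homeomorphism of order $n\geq2$ generates a group $h\langle R_{1/n}\rangle h^{-1}$ with $h$ orientation-preserving. It has exactly two fixed points, both of index $1$. A periodic orientation-reversing homeomorphism with a fixed point is conjugate to the reflection in a great circle. We call it a \emph{reflection}, and we call its fixed circle its \emph{mirror}. We also recall that every orientation-preserving homeomorphism of $\s^2$ is isotopic to the identity (see \cite{kneser}).

\subsection{Sign functions}\label{signs}

Let $M$ be the monoid of continuous maps $\s^2\to\s^2$ of degree $1$. Its fundamental group has order $2$ and is generated by the loop $(R_t)_{0\leq t\leq1}$ (see \cite{hansen}). The universal cover $\widetilde M$ is a topological monoid, and the kernel of $\widetilde M\to M$ is generated by a central involution $\iota$. Let $(\widetilde R_t)_{t\in\R}$ be the lift of $(R_t)$ with $\widetilde R_0=1$. Then $\widetilde R_{t+1}=\iota\widetilde R_t$.

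Let $b:\s^2\to\s^2$ be continuous of degree $-1$, and let $M_b\subset M$ be the set of maps avoided by $b$. This set is contractible: move $f(x)$ to the antipode of $b(x)$ along the shortest arc. Hence its preimage $\widetilde M_b$ has two components, which are exchanged by $\iota$. A \emph{sign function} of $b$ is a function $w:\widetilde M_b\to\{\pm1\}$ equal to $1$ on one component and to $-1$ on the other. There are two of them, $w$ and $-w$. They have the following properties.

\begin{enumerate}
\item If $\gamma\in\widetilde M$ lies over a homeomorphism $g$, then $x\mapsto w(\gamma^{-1}x)$ is a sign function of $gb$.
\item Let $x,x'$ lie over $f,f'\in M_b$. The product $w(x)w(x')$ does not change when $b$ moves continuously among the maps that avoid $f$ and $f'$. Indeed, the contraction above depends continuously on $b$.
\end{enumerate}

\subsection{The twist of a map avoiding two rotations}

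Let $\lambda\neq1$ have modulus $1$, and let $b$ be a continuous map avoiding both the identity and $z\mapsto\lambda z$. Then $b(0)\neq0$ and $b(\infty)\neq\infty$. Hence $v_b(z)=b(z)/z$ defines a continuous map $\s^2\to\s^2\setminus\{1,\lambda\}$, with $v_b(0)=\infty$ and $v_b(\infty)=0$. The function
$$u_b(z)=\frac{v_b(z)-\lambda}{v_b(z)-1}=\frac{b(z)-\lambda z}{b(z)-z}$$
maps $\s^2$ to $\C^*$, and it satisfies $u_b(0)=1$ and $u_b(\infty)=\lambda$. Let $L_b$ be its continuous logarithm with $L_b(0)=0$. The \emph{twist} of $b$ is the real number
$$\tau(b,\lambda)=L_b(\infty)/2\pi i.$$

We will compute twists with the following observation. Let $0<\alpha<1$ and $\alpha-1<\rho<\alpha$. When $v$ goes from $\infty$ to $0$ along the ray of argument $2\pi\alpha$,
\begin{equation}\label{ray}
\text{the variation of }\ \log\frac{v-e^{2\pi i\rho}}{v-1}\ \text{ equals }\ 2\pi i\rho .
\end{equation}
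Indeed, this variation is congruent to $2\pi i\rho$ modulo $2\pi i$, is continuous in $\rho$, and vanishes for $\rho=0$.

\begin{lemma}\label{twist}
Suppose that $\rho=\tau(b,\lambda)$ satisfies $|\rho|<1$. Then $w(\widetilde R_\rho)=w(\widetilde R_0)$ for each sign function $w$ of $b$.
\end{lemma}

\begin{proof}
Choose $\alpha\in(0,1)$ with $\alpha-1<\rho<\alpha$, and put $b_\alpha(z)=e^{2\pi i\alpha}/\bar z$. This map avoids $R_t$ for all $t$ between $0$ and $\rho$, so the conclusion holds for $b_\alpha$. By \eqref{ray}, its twist is $\rho$. It suffices to join $b$ to $b_\alpha$ through maps avoiding $R_0$ and $R_\rho$.

We have
$$u_b-1=\frac{(1-\lambda)z}{b(z)-z},\qquad u_b-\lambda=\frac{(1-\lambda)b(z)}{b(z)-z}.$$
Therefore the continuous function $L=L_b:\s^2\to\C$ has the following property: $L(z)/z$ has a finite limit at $0$, and $z(L(z)-2\pi i\rho)$ has a finite limit at $\infty$. Conversely, if $L$ has this property, then
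$$z\longmapsto z\,\frac{e^{L(z)}-\lambda}{e^{L(z)}-1}$$
extends to a continuous self-map of $\s^2$ avoiding $R_0$ and $R_\rho$. For $L=L_b$, this map is $b$. The functions $(1-s)L_b+sL_{b_\alpha}$, $0\leq s\leq1$, all have the property, and they give the required homotopy.
\end{proof}

\subsection{Families of sets and stationary measures}

The next result is due to Dudley (see \cite{dudley}).

\begin{prop}\label{dud}
Let $\mathcal C$ be a family of measurable subsets of a probability space $(\Omega,\beta)$. Suppose that, for some $k$, there is no $k$-element subset of $\Omega$ on which $\mathcal C$ induces all $2^k$ subsets. Then $\mathcal C$ is totally bounded for the pseudometric $\beta(A\triangle B)$.
\end{prop}

Let $\mu$ be a symmetric probability measure on a group $\Gamma$, whose support is finite and generates $\Gamma$. Suppose that $\Gamma$ acts by homeomorphisms on a compact metric space $Z$. A measure $\nu\in\Prob(Z)$ is \emph{stationary} if $\sum_g\mu(g)\,g\nu=\nu$. Stationary measures form a nonempty compact convex set, and their supports are invariant. Let $\omega=(g_n)_{n\in\Z}$ have law $\PP=\mu^{\Z}$, and let $S\omega=(g_{n+1})_{n\in\Z}$. We use the following classical facts (see \cite{fur} and \cite[Chapter 2]{bq}).

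\begin{prop}\label{stat}
Let $\nu$ be an extreme stationary measure on $Z$. Then the weak limit
$$\nu_\omega=\lim_{n\to\infty}g_0g_{-1}\cdots g_{1-n}\,\nu$$
exists almost surely, and $\nu_{S\omega}=g_1\nu_\omega$. The transformation $(\omega,x)\mapsto(S\omega,g_1x)$ preserves the measure $d\nu_\omega(x)\,d\PP(\omega)$ and is ergodic.
\end{prop}

\section{Burnside problem for groups with an invariant set of walls}

In this section we prove Theorem C. We use the walls to build a compact metric space on which $\Gamma$ acts. A random walk then either contracts an open set, which forces the space to be finite, or acts by isometries, in which case Schur's theorem applies.

\subsection{An action on a compact metric space}

Conditions (i) and (ii) pass to the closure of $\Omega$ in $\{\pm1\}^\Gamma$, so we may assume that $\Omega$ is compact. Fix $\mu$ as above and a stationary measure $\beta$ on $\Omega$. For every Borel set $B\subset\Omega$,
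\begin{equation}\label{harm}
\sum_g\mu(g)\,\beta(gB)=\beta(B).
\end{equation}
Let $\mathcal L$ be the space of Borel functions $\Omega\to\{\pm1\}$ modulo $\beta$-null sets, with the complete metric $d(x,y)=\beta\{x\neq y\}$. By \eqref{harm}, the formula $(gx)(w)=x(g^{-1}w)$ defines an action of $\Gamma$ on $\mathcal L$ by Lipschitz maps, and
\begin{equation}\label{harmd}
\sum_g\mu(g)\,d(gx,gy)=d(x,y).
\end{equation}
Each $\gamma\in\Gamma$ defines a point $\hat\gamma\in\mathcal L$ by $\hat\gamma(w)=w(\gamma)$, and $g\hat\gamma=\widehat{g\gamma}$. By (ii) and Proposition \ref{dud}, the closure of $\{\hat\gamma:\gamma\in\Gamma\}$ is compact. We fix a minimal nonempty closed invariant subset $Z$ of this closure.

Given $\gamma\in\Gamma$, write $\gamma=c^p$ with $c$ as in (i) and $|p|\leq n$, and put $\ell(\gamma)=|p|/n$. Item (1) below shows that this number does not depend on the choices.

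\begin{lemma}\label{angle}
Let $x\in Z$ and $\gamma\in\Gamma$.
\begin{enumerate}
\item[(1)] For every $N\geq1$, we have $\bigl|\sum_{j=0}^{N-1}d(\gamma^jx,\gamma^{j+1}x)-N\ell(\gamma)\bigr|\leq1$.
\item[(2)] If $\gamma\neq1$ and $j=\lfloor2/\ell(\gamma)\rfloor$, then $d(x,\gamma^jx)\leq d(\gamma^jx,\gamma^{j+1}x)$.
\item[(3)] If $\gamma\neq1$, then some power $\gamma'$ of $\gamma$ satisfies $\ell(\gamma')\geq2/3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $x$ is a limit of points $\hat g$, the sequence $((c^ix)(w))_{i\in\Z}$ is $n$-alternating for almost every $w$. Thus any $|p|$ consecutive steps contain at most one change of sign, and the number of changes in $N|p|$ consecutive steps differs from $N|p|/n$ by at most $1$. Integrating in $w$ gives (1).

In (2) we have $j|p|\leq2n<(j+1)|p|$. Hence $x=c^{\pm2n}x$ occurs between $\gamma^jx$ and $\gamma^{j+1}x$ in the sequence $(c^ix)$. This stretch contains at most one change of sign, which proves (2).

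Finally, if $\gamma$ has order $q\geq2$, then $\langle\gamma\rangle=\langle c^{2n/q}\rangle$. This group contains an element $\gamma'$ with $\ell(\gamma')=2\lfloor q/2\rfloor/q\geq2/3$.
\end{proof}

For a nonempty subset $V\subset Z$, let $\Cut(V)\subset\Omega$ be the union of the sets $\{x\neq y\}$, where $x$ and $y$ run through a countable dense subset of $V$. Up to a null set, it does not depend on this subset, and it increases with $V$. Put $\kappa(V)=\beta(\Cut(V))$. Then $\diam V\leq\kappa(V)$, and \eqref{harm} gives
\begin{equation}\label{harmk}
\sum_g\mu(g)\,\kappa(gV)=\kappa(V).
\end{equation}

\begin{lemma}\label{domination}
Every point of $Z$ has open neighborhoods $V$ in $Z$ with $\kappa(V)$ arbitrarily small.
\end{lemma}

\begin{proof}
Let $f(x)$ be the infimum of $\kappa(V)$ over the open neighborhoods of $x$. The function $f$ is upper semicontinuous, and $\sum_g\mu(g)f(gx)=f(x)$ by \eqref{harmk}. The set where $f$ is maximal is therefore nonempty, closed and invariant. By minimality, $f$ is a constant $\kappa_0$.

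Suppose that $\kappa_0>0$, and let $k$ be as in (ii). Choose a nonempty open set $V$ with $\kappa(V)<(1+2^{-k})\kappa_0$. If $V'\subset V$ is open and nonempty, then $\Cut(V)\setminus\Cut(V')$ has measure less than $2^{-k}\kappa_0$. So for any family of at most $2^k$ such sets $V'$, the intersection of the sets $\Cut(V')$ has positive measure.

By induction on $j\leq k$, we construct sets $B_1,\dots,B_j\subset\Omega$ of positive measure and nonempty open sets $V_\sigma\subset V$, for $\sigma\in\{\pm1\}^j$, such that every $x\in V_\sigma$ satisfies
\begin{equation}\label{mostly}
\beta\{w\in B_i:x(w)\neq\sigma_i\}<2^{-k}\beta(B_i)\qquad(1\leq i\leq j).
\end{equation}
For $j=0$ we take $V$ itself. Suppose that step $j<k$ is done. The set $\bigcap_\sigma\Cut(V_\sigma)$ has positive measure, and it is defined using countably many points. Hence there are a set $B_{j+1}$ of positive measure and points $x_\sigma^\pm\in V_\sigma$ with $x_\sigma^\pm=\pm1$ on $B_{j+1}$, for all $\sigma$. We take for $V_{(\sigma,\pm1)}$ a small neighborhood of $x_\sigma^\pm$ in $V_\sigma$.

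The inequalities \eqref{mostly} are open conditions in $\mathcal L$. So for each $\sigma\in\{\pm1\}^k$ they are satisfied by a point $\hat\gamma_\sigma$ with $\gamma_\sigma\in\Gamma$. For each $i$, the $2^k$ sets $\{\hat\gamma_\sigma\neq\sigma_i\}$ do not cover $B_i$. Choose $w_i\in B_i$ outside all of them. Then $w_i(\gamma_\sigma)=\sigma_i$ for all $i$ and $\sigma$, which contradicts (ii).
\end{proof}

Fix an extreme stationary measure $\nu$ on $Z$. It has full support, by minimality. With the notation of Proposition \ref{stat}, put
$$\gamma_n=g_n\cdots g_1,\qquad F_\omega=\supp\nu_\omega,\qquad m=\int\nu_\omega\otimes\nu_\omega\,d\PP(\omega).$$
By \eqref{harmd} and \eqref{harmk}, the sequences $d(\gamma_nx,\gamma_ny)$ and $\kappa(\gamma_nV)$ are bounded nonnegative martingales.

\begin{lemma}\label{walk}
For almost every $\omega$, the following assertions hold:
\begin{enumerate}
\item[(1)] the family $(\gamma_n)_{n\geq1}$ is equicontinuous at $\nu_\omega$-almost every point of $Z$;
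\item[(2)] $d(gx,gy)=d(x,y)$ for all $x,y\in F_\omega$ and $g\in\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $y\in Z$, and choose neighborhoods $V_i$ of $y$ with $\kappa(V_i)<4^{-i}$. By the maximal inequality, the probability that $\sup_n\kappa(\gamma_nV_i)>2^{-i}$ is at most $2^{-i}$. By the Borel--Cantelli lemma, $(\gamma_n)$ is almost surely equicontinuous at $y$. Since $\nu_\omega$ is independent of $(g_n)_{n\geq1}$, Fubini's theorem gives (1).

The measure $m$ is stationary for the diagonal action. Together with \eqref{harmd}, this gives
$$\int\sum_g\mu(g)\bigl(d(gx,gy)-d(x,y)\bigr)^2dm=\int d^2\,dm-\int d^2\,dm=0.$$
Hence $d$ is $\Gamma$-invariant on the invariant set $\supp m$. Almost surely this set contains $F_\omega\times F_\omega$, and (2) follows.
\end{proof}

\subsection{The contracting case}

\begin{prop}\label{contract}
Suppose that $m\{0<d<\delta\}=0$ for some $\delta>0$. Then $\Gamma$ is finite.
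\end{prop}

\begin{proof}
If $(x,y)$ has law $\nu\otimes\nu$ and is independent of $\omega$, then the law of $(\gamma_nx,\gamma_ny)$ tends to $m$. So for $\nu\otimes\nu$-almost every pair $(x,y)$, the martingale $d(\gamma_nx,\gamma_ny)$ converges almost surely to a limit outside $(0,\delta)$.

By Lemma \ref{domination}, there is a nonempty open set $V$ with $\kappa(V)<\delta/8$. Sampling points independently from the normalized restriction of $\nu$ to $V$, we find a sequence $(x_i)$, dense in $V$, all of whose pairs have the property above. Let $\varepsilon>0$, and choose a finite set $D=\{x_1,\dots,x_r\}$ with $\kappa(V)-\kappa(D)<\varepsilon/4$. Apply the maximal inequality to two nonnegative martingales: with probability at least $1/2$,
$$\kappa(\gamma_nV)\leq\delta/2\quad\text{and}\quad\kappa(\gamma_nV)-\kappa(\gamma_nD)\leq\varepsilon\qquad\text{for all }n.$$
Almost surely on this event, each $d(\gamma_nx_i,\gamma_nx_j)$ tends to $0$. Then $\kappa(\gamma_nD)\to0$, and so $\limsup_n\diam(\gamma_nV)\leq\varepsilon$. Thus $V$ has translates of arbitrarily small diameter.

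Suppose that $V$ has a nonempty proper open subset $V'$. The translates of $V'$ cover $Z$, by minimality. Using a Lebesgue number of this cover, we find $g\in\Gamma$ with $gV\subset V'$. This is impossible, because $g$ has finite order. Hence $V$ is a single point, and $Z$ is finite. By Lemma \ref{angle}(1), an element $\gamma$ with a fixed point in $Z$ has $\ell(\gamma)=0$, so it is trivial. Therefore $\Gamma$ is finite.
\end{proof}

\subsection{The isometric case}

\begin{prop}\label{isom}
Suppose that $m\{0<d<\delta\}>0$ for every $\delta>0$. Then $\Gamma$ acts on $Z$ by isometries.
\end{prop}

\begin{proof}
By Lemma \ref{walk}(2), it suffices to prove that $F_\omega=Z$ almost surely. Fix $\delta>0$. We show that, almost surely, every point of $Z$ is within distance $\delta$ of $F_\omega$.

\emph{Step 1: a recurrent subsequence.} The event that $F_\omega$ has two points at a distance in $(0,\delta)$ has positive probability. It is shift-invariant, because $F_{S\omega}=g_1F_\omega$ is isometric to $F_\omega$. So it has probability $1$.

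Let $\Lambda$ be the law of $(\nu_\omega,x)\in\Prob(Z)\times Z$ under $d\nu_\omega(x)\,d\PP(\omega)$. Almost surely $\{\nu_\omega\}\times F_\omega\subset\supp\Lambda$. Fix a metric on $\Prob(Z)$ defining the weak topology. Let $E_{\varepsilon,N}$ be the event that $g_0\cdots g_{1-n}\nu$ is $\varepsilon$-close to $\nu_\omega$ for all $n\geq N$. Its probability tends to $1$ as $N\to\infty$. If $S^n\omega\in E_{\varepsilon,N}$ and $n\geq N$, then $\gamma_n\nu$ is $\varepsilon$-close to $\gamma_n\nu_\omega$.

If $O$ is an open set meeting $\supp\Lambda$, then the set
$$\{(\omega,x):(\nu_\omega,x)\in O,\ \omega\in E_{\varepsilon,N}\}$$
has positive measure for large $N$. By ergodicity, almost every orbit visits it infinitely often. Let $O$ run through a countable base, and let $\varepsilon$ be rational. We conclude that for almost every $\omega$, for $\nu_\omega$-almost every $y_0$, and for every $y_1\in F_\omega$, there is a subsequence $(h_i)$ of $(\gamma_n)$ with
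\begin{equation}\label{return}
h_i\nu_\omega\to\nu_\omega,\qquad h_i\nu\to\nu_\omega,\qquad h_iy_0\to y_1.
\end{equation}
Fix a typical $\omega$ and write $F=F_\omega$. The admissible points $y_0$ are dense in $F$, so we can arrange that $\eta=d(y_0,y_1)$ belongs to $(0,\delta)$.

\emph{Step 2: the limit isometry.} The maps $h_i|_F$ preserve distances. After extraction, they converge uniformly to a distance-preserving map $\psi:F\to Z$. By \eqref{return}, $\psi$ preserves $\nu_\omega$, so $\psi(F)=F$. Moreover $\psi(y_0)=y_1$.

Call $y\in F$ \emph{good} if $(\gamma_n)$ is equicontinuous at $\psi^jy$ for every $j\geq0$. By Lemma \ref{walk}(1), $\nu_\omega$-almost every point is good. If $y$ is good, an induction on $j$ shows that
\begin{equation}\label{track}
z_i\to y\ \text{ in }Z\quad\Longrightarrow\quad h_i^jz_i\to\psi^jy\ \text{ for every }j\geq0.
\end{equation}
Take $z_i=y$ and apply Lemma \ref{angle}(1). Since $\psi$ is an isometry, we get $\limsup_i|\ell(h_i)-d(y,\psi y)|\leq1/N$ for every $N$. So $\ell(h_i)\to d(y,\psi y)$ for every good $y$. As good points are dense in $F$, the function $d(y,\psi y)$ is constant on $F$. Its value at $y_0$ is $\eta$, and hence $\ell(h_i)\to\eta$. After a further extraction, $j=\lfloor2/\ell(h_i)\rfloor\geq2$ does not depend on $i$.

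\emph{Step 3: conclusion.} Suppose that the open set $V=\{x\in Z:d(x,F)>\delta\}$ is nonempty. Then $\nu(V)>0$. After extraction, the measures $h_i(\nu|_V)$ converge to a nonzero measure, which is at most $\nu_\omega$ by \eqref{return}. Its support therefore contains a good point $y$, and there are $x_i\in V$ with $h_ix_i\to y$. By \eqref{track}, we have $h_i^jx_i\to\psi^{j-1}y$ and $h_i^{j+1}x_i\to\psi^jy$. Lemma \ref{angle}(2) now gives
$$\limsup_i\,d(x_i,\psi^{j-1}y)\leq d(\psi^{j-1}y,\psi^jy)=\eta<\delta.$$
This contradicts $x_i\in V$.
\end{proof}

\begin{proof}[\textbf{End of the proof of Theorem C}]
By Propositions \ref{contract} and \ref{isom}, we may assume that $\Gamma$ acts on $Z$ by isometries. Fix $x\in Z$. Lemma \ref{angle}(1) gives $d(x,\gamma x)=\ell(\gamma)$ for all $\gamma$. The isometry group of $Z$ is compact. By the Peter--Weyl theorem, it has a finite-dimensional unitary representation whose kernel is contained in $\{g:d(x,gx)<1/2\}$. By Lemma \ref{angle}(3), the resulting representation of $\Gamma$ is faithful. Since $\Gamma$ is finitely generated, and periodic by (i), Schur's theorem shows that it is finite.
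\end{proof}

\section{Burnside problem for groups avoided by an orientation-reversing homeomorphism}

In this section we prove Theorem B. Let $G$ be as in its statement, and let $\Gamma$ be the preimage of $G$ in $\widetilde M$. It is a central extension of $G$ by $\{1,\iota\}$, so it is finitely generated. We show that sign functions satisfy the two conditions of Theorem C.

\subsection{Signs along a cyclic subgroup}

\begin{lemma}\label{gap}
Let $n\geq2$, and let $b$ be an orientation-reversing homeomorphism avoiding $\langle R_{1/n}\rangle$. Then there is $\alpha\in(0,1)\setminus\frac1n\Z$ such that $\tau(b,e^{2\pi i\rho})=\rho$ for every nonzero $\rho\in(\alpha-1,\alpha)\cap\frac1n\Z$.
\end{lemma}

\begin{proof}
The map $v_b$ omits the $n$-th roots of unity. These divide the unit circle into $n$ open arcs. The compact set $Y=\{|v_b|=1\}$ separates $0$ from $\infty$, and it contains none of the points $0$, $\infty$, $b^{-1}(0)$, $b^{-1}(\infty)$. Recall that a compact subset of $\s^2$ separates two points only if one of its components does (see \cite{newman}). We claim that exactly one component of $Y$ separates $0$ from $\infty$.

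Let $K$ be such a component. Since $v_b(K)$ lies in one arc, the maps $z\mapsto z$ and $z\mapsto b(z)$ from $K$ to $\C^*$ are homotopic. Alexander duality identifies the group of homotopy classes of maps $K\to\C^*$ with $\widetilde H_0(\s^2\setminus K;\Z)$. Under this identification, a M\"obius map with zero $p$ and pole $q$ corresponds to $[p]-[q]$. Because $b$ reverses the orientation, we obtain
$$[0]-[\infty]=[b^{-1}(\infty)]-[b^{-1}(0)].$$
The left-hand side is nonzero. Hence $b^{-1}(\infty)$ and $0$ lie in the same component of $\s^2\setminus K$.

Suppose that $K'$ is a second such component. Consider the first and last points of $K\cup K'$ on a path from $0$ to $\infty$. They show that, after exchanging the names if necessary, $K$ lies in the component of $\s^2\setminus K'$ containing $0$, and $K'$ lies in the component of $\s^2\setminus K$ containing $\infty$. The latter component does not contain $b^{-1}(\infty)$. So $K$ lies in a bounded complementary component of $K'$, and $b(K')$ lies in a bounded complementary component of $b(K)$. It follows that
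$$\max_K|z|<\max_{K'}|z|\qquad\text{and}\qquad\max_{K'}|b(z)|<\max_K|b(z)|.$$
This is absurd, because $|b(z)|=|z|$ on $Y$. The claim is proved.

Let $I$ be the arc containing $v_b(K)$, and choose $\alpha\in(0,1)$ with $e^{2\pi i\alpha}\in I$. The set $Y\setminus v_b^{-1}(I)$ is compact, and none of its components separates $0$ from $\infty$. So some path from $0$ to $\infty$ misses it. The image of this path under $v_b$ lies in $\{|v|\neq1\}\cup I$. This domain is simply connected, contains no $n$-th root of unity, and contains the ray of argument $2\pi\alpha$. The twist can therefore be computed along that ray, and \eqref{ray} gives the result.
\end{proof}

\begin{coro}\label{blocks}
Let $b$ be as in Lemma \ref{gap}, and let $w$ be a sign function of $b$. Then the sequence $(w(\widetilde R_{j/n}))_{j\in\Z}$ is $n$-alternating. Moreover, for $\theta\in(0,1)\cap\frac1n\Z$,
$$\tau(b,e^{2\pi i\theta})=\begin{cases}\theta&\text{if }w(\widetilde R_\theta)=w(\widetilde R_0),\\ \theta-1&\text{otherwise.}\end{cases}$$
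\end{coro}

\begin{proof}
By Lemmas \ref{twist} and \ref{gap}, we have $w(\widetilde R_\rho)=w(\widetilde R_0)$ for the $n$ values of $\rho$ in $(\alpha-1,\alpha)\cap\frac1n\Z$. Both assertions follow, since $w(\widetilde R_{\rho+1})=-w(\widetilde R_\rho)$.
\end{proof}

We transfer this to an arbitrary coset $\langle g\rangle a\subset G$, where $g$ has order $n\geq2$. Write $\langle g\rangle=h\langle R_{1/n}\rangle h^{-1}$ with $h$ orientation-preserving. Let $(c_t)$ be the lift of $(hR_th^{-1})$ with $c_0=1$, and let $x\in\Gamma$ lie over $a$. The homeomorphism $f\mapsto hfh^{-1}a$ of $M$ lifts to a homeomorphism of $\widetilde M$ sending $\widetilde R_t$ to $c_tx$. If $b$ avoids $\langle g\rangle a$, then $b'=h^{-1}ba^{-1}h$ avoids $\langle R_{1/n}\rangle$. Each sign function $w$ of $b$ pulls back to a sign function $w'$ of $b'$, and
\begin{equation}\label{transfer}
w'(\widetilde R_t)=w(c_tx)\qquad\text{for }t\in\tfrac1n\Z.
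\end{equation}

\subsection{A bound on the number of independent signs}

\begin{prop}\label{vc}
Let $b$ be an orientation-reversing homeomorphism, let $k\geq1$, and let $g_0,\dots,g_k\in G$. Let $w_j$ be a sign function of $b_j=g_jb$. For each $\sigma\in\{0,1\}^k$, let $x_\sigma\in\Gamma$ lie over $a_\sigma\in G$. Suppose that every $b_j$ avoids every coset $\langle a_{\sigma'}a_\sigma^{-1}\rangle a_\sigma$, and that
$$w_0(x_\sigma)=1,\qquad w_j(x_\sigma)=(-1)^{\sigma_j}\quad(1\leq j\leq k).$$
Then $2^k-1\leq k^2(k+1)^4$.
\end{prop}

\begin{proof}
The maps $b_j$ are pairwise distinct, since no two of the $w_j$ agree up to sign. The maps $a_\sigma$ are pairwise distinct too: if $a_\sigma=a_{\sigma'}$, then the condition on $w_0$ forces $x_\sigma=x_{\sigma'}$, and so $\sigma=\sigma'$.

Let $U\subset\s^2\times\s^2$ be the complement of the graphs of $b_0,\dots,b_k$. It is an oriented open $4$-manifold, and it contains the graph $\Sigma_\sigma$ of each $a_\sigma$. We estimate a twisted Betti number of $U$ from above and from below.

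\emph{Step 1: a local system.} View $\s^2$ as the space of lines in $\C^2$. The maps $b_j$ have the same degree, so they pull the tautological line bundle back to isomorphic bundles. Thus there are a complex line bundle $E$ over $\s^2$ and continuous maps $\hat b_j:E\to\C^2$, sending each fiber $E_x$ linearly onto the line $b_j(x)$. Define $\varphi_j:U\to\C^*$ by
$$\varphi_j(x,y)=\frac{\det(\hat y,\hat b_j(e))}{\det(\hat y,\hat b_0(e))},$$
where $\hat y\in y$ and $e\in E_x$ are any nonzero vectors. Fix an irrational number $t$. Let $\xi$ be the unitary local system of rank one on $U$ whose holonomy along a loop is $e^{2\pi itN}$, where $N$ is the winding number of $\varphi_1\cdots\varphi_k$ along the loop. Put $D=\dim H_2(U;\xi)$.

\emph{Step 2: an upper bound for $D$.} Let $P$ be the set of points at which two of the $b_j$ agree. We have $b_i(x)=b_j(x)$ exactly when $b(x)$ is fixed by $g_i^{-1}g_j$. Hence $2\leq|P|\leq k(k+1)$.

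Let $U'$ be the part of $U$ lying over $\s^2\setminus P$ under the first projection. It is a locally trivial bundle. Its base is homotopy equivalent to a wedge of $|P|-1$ circles, and its fiber to a wedge of $k$ circles. The spectral sequence of the bundle gives $\dim H_2(U';\xi)\leq k(|P|-1)$. The closed subset $U\setminus U'$ is a disjoint union of $|P|$ connected surfaces, so $\dim H^2_c(U\setminus U';\xi)\leq|P|$. By Poincar\'e duality and the exact sequence
$$H^2_c(U';\xi)\to H^2_c(U;\xi)\to H^2_c(U\setminus U';\xi),$$
we obtain
\begin{equation}\label{betti}
D\leq(k+1)|P|\leq k(k+1)^2.
\end{equation}

\emph{Step 3: intersection numbers.} Each $\Sigma_\sigma$ is a sphere, so $\xi$ has a flat unit section over it. With this section, $\Sigma_\sigma$ defines a class in $H_2(U;\xi)$. Let $Q(\sigma,\sigma')$ be the matrix of the Hermitian intersection form on these classes. Its rank is at most $D$. We claim that
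\begin{equation}\label{gram}
|Q(\sigma,\sigma')|^2=2+2\cos\bigl(2\pi t\,|\sigma-\sigma'|\bigr),
\end{equation}
where $|\sigma-\sigma'|$ is the number of indices at which $\sigma$ and $\sigma'$ differ.

To compute $Q(\sigma,\sigma)$, move $\Sigma_\sigma$ inside $U$ to the graph of $R_\varepsilon a_\sigma$, with $\varepsilon>0$ small. The two graphs meet at two points, each with intersection number $1$. These points do not move during the homotopy, so the sections agree there. Hence $Q(\sigma,\sigma)=2$.

Now let $\sigma\neq\sigma'$, and put $a=a_\sigma$ and $a'=a_{\sigma'}$. Write $a'a^{-1}=hR_\theta h^{-1}$, with $h$ orientation-preserving and $0<\theta<1$, and put $\lambda=e^{2\pi i\theta}$. The two graphs meet only over $p=a^{-1}h(0)$ and $p'=a^{-1}h(\infty)$, each time with intersection number $1$. So $Q(\sigma,\sigma')$ is a sum of two complex numbers of modulus $1$. Up to inversion, their ratio is the holonomy of the loop that runs in $\Sigma_\sigma$ over a path from $p$ to $p'$, and returns in $\Sigma_{\sigma'}$ over the same path.

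The winding number of $\varphi_j$ along this loop is the winding number of
$$x\longmapsto\frac{\varphi_j(x,a(x))}{\varphi_j(x,a'(x))}=\chi\bigl(a(x),a'(x);b_j(x),b_0(x)\bigr)$$
along the path. Here
$$\chi(y,y';q,q')=\frac{(y-q)(y'-q')}{(y-q')(y'-q)}$$
is the cross-ratio. It belongs to $\C^*$ whenever $\{y,y'\}\cap\{q,q'\}=\emptyset$, and it equals $1$ when $y=y'$. Since $h^{-1}$ is isotopic to the identity, applying it to the four entries does not change the winding number. Put $z=h^{-1}a(x)$ and $b_j'=h^{-1}b_ja^{-1}h$. The function becomes
$$\chi\bigl(z,\lambda z;b_j'(z),b_0'(z)\bigr)=u_{b_0'}(z)/u_{b_j'}(z),$$
where $z$ goes from $0$ to $\infty$. Its winding number is $\tau_0-\tau_j$, where $\tau_j=\tau(b_j',\lambda)$.

We have $x_{\sigma'}\in\{c_\theta x_\sigma,\iota c_\theta x_\sigma\}$. By Corollary \ref{blocks} and \eqref{transfer}, each $\tau_j$ belongs to $\{\theta,\theta-1\}$, and $\tau_j=\tau_0$ if and only if
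$$w_j(x_\sigma)w_j(x_{\sigma'})=w_0(x_\sigma)w_0(x_{\sigma'}),$$
that is, if and only if $\sigma_j=\sigma'_j$. The nonzero differences $\tau_0-\tau_j$ are thus all equal to $1$ or all equal to $-1$. Their sum is $\pm|\sigma-\sigma'|$, which proves \eqref{gram}.

\emph{Step 4: a lower bound for $D$.} The matrix $|Q|^2$ is the entrywise product of $Q$ and $\overline Q$, so its rank is at most $D^2$. On the other hand, $\cos(2\pi t|\sigma-\sigma'|)$ is a convolution kernel on $(\Z/2\Z)^k$. On a character that is nontrivial on exactly $l$ factors, its eigenvalue is
$$\operatorname{Re}\bigl[(1+e^{2\pi it})^{k-l}(1-e^{2\pi it})^l\bigr]=2^k\cos^{k-l}(\pi t)\,\sin^l(\pi t)\,\cos\bigl(k\pi t-l\pi/2\bigr).$$
This is nonzero, because $t$ is irrational. The kernel therefore has rank $2^k$. By \eqref{gram}, the matrix $|Q|^2$ has rank at least $2^k-1$. Hence $2^k-1\leq D^2$, and \eqref{betti} completes the proof.
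\end{proof}

\begin{proof}[\textbf{End of the proof of Theorem B}]
Suppose that $G$ is finite. By Proposition \ref{kerek}, we may assume that $G\subset SO(3)$. Choose $R\in SO(3)$ such that no $g^{-1}R$, with $g\in G$, has eigenvalue $-1$. Then $-R$ avoids $G$. So (1) implies (2). Clearly (2) implies (3).

Assume (3). Write $G$ as an increasing union of finite sets $F_i$. Choose an orientation-reversing homeomorphism $b^{(i)}$ avoiding $F_i$, and a sign function $w^{(i)}$ of $b^{(i)}$. After extraction, the $w^{(i)}$ converge pointwise to a wall $w$ of $\Gamma$. Let $\Omega=\Gamma w$. If $\gamma\in\Gamma$ lies over $g$, then $\gamma w^{(i)}$ is a sign function of $gb^{(i)}$. For large $i$, this homeomorphism avoids any prescribed finite subset of $G$, and $\gamma w^{(i)}$ agrees with $\gamma w$ on any prescribed finite subset of $\Gamma$.

We check condition (i) of Theorem C. For the elements $1$ and $\iota$, take $c=\iota$. For an element lying over some $g$ of order $n\geq2$, take $c=c_{1/n}$, in the notation of \eqref{transfer}. Then $c^n=\iota$, so $c$ has order $2n$ and generates the preimage of $\langle g\rangle$. The required sequences are $n$-alternating by Corollary \ref{blocks} and \eqref{transfer}.

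We check condition (ii). If $31$ walls of $\Omega$ were independent, then for large $i$ the hypotheses of Proposition \ref{vc} would hold with $b=b^{(i)}$ and $k=30$. This is impossible, since $2^{30}-1>10^9>30^2\cdot31^4$.

By Theorem C, the group $\Gamma$ is finite, and hence so is $G$.
\end{proof}

\section{Burnside problem for groups containing an orientation-reversing element}

In this section we prove Theorem A. If $G$ contains no reflection, then any orientation-reversing element of $G$ avoids the orientation-preserving subgroup, and Theorem B applies directly. Reflections are handled by a perturbation.

\begin{lemma}\label{refl}
Let $r_1,\dots,r_s$ be distinct reflections in a periodic group $G$ of homeomorphisms of $\s^2$. Then there are orientation-preserving homeomorphisms, arbitrarily close to the identity, that avoid all the $r_i$.
\end{lemma}

\begin{proof}
For $s=1$, conjugate $r_1$ to the reflection in the equator and use a small rotation about the poles. Assume that $s\geq2$, and let $C_i$ be the mirror of $r_i$. Two of the $r_i$ generate a finite dihedral group. By Proposition \ref{kerek}, their mirrors meet in exactly two points. We call these points \emph{vertices}.

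Let $p$ be a vertex, let $r_i$ fix $p$, and let $A$ be the group of orientation-preserving elements of $G$ fixing $p$. Every element of $r_iA$ is a reflection, hence an involution. So $r_i$ conjugates each element of $A$ to its inverse, and $A$ is abelian. The reflections $r_j$ that fix $p$ therefore generate a finite group. By Proposition \ref{kerek}, there is an orientation-preserving coordinate $\s^2\to\C\cup\{\infty\}$ in which $p=0$ and these reflections are Euclidean reflections in lines through $0$.

We now give a neighborhood of $\bigcup_iC_i$ a smooth structure in which each $r_i$ is smooth near $C_i$. Take pairwise disjoint small closed disks around the vertices, round in the coordinates above, each meeting only the mirrors through its center. Outside the interiors of the disks, the mirrors form finitely many disjoint arcs. Let $e\subset C_i$ be one of them. By the Schoenflies theorem, there is a thin rectangle on one side of $C_i$, with base $e$, which meets the disks exactly in its two lateral sides. Together with its image under $r_i$, it forms a band with coordinates $(x,y)$ in which $r_i(x,y)=(x,-y)$. We choose $y$ proportional to arc length on the lateral sides, and we take the bands pairwise disjoint. Gluing the bands to the disks, using polar coordinates near the boundaries of the disks, gives the required smooth structure.

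Choose a point $o$ outside the mirrors, and orient each mirror so that $o$ lies on its left. We look for a smooth vector field $X$, compactly supported in our neighborhood, such that at each point of each $C_i$ the vector $X+Dr_i(X)$ is a positive tangent vector of $C_i$. This condition is convex, so by a partition of unity it suffices to satisfy it locally. This is immediate away from the vertices. At a vertex, use the coordinate above. A mirror is then a line with positive direction $e$ satisfying $\operatorname{Im}(o\bar e)>0$. The constant field obtained by rotating the vector $o$ through the angle $-\pi/2$ has positive scalar product with each such $e$, as required.

Let $(\phi_t)$ be the flow of $X$, extended by the identity. We claim that $\phi_t$ avoids every $r_i$ for small $t>0$. Otherwise, there are an index $i$, positive times $t_n\to0$ and points $x_n\to x$ with $\phi_{t_n}(x_n)=r_i(x_n)$. Then $x\in C_i$. Let $f$ be a smooth function near $x$ with positive derivative along $C_i$, and put $u=f+f\circ r_i$. This function is $r_i$-invariant, and $du(X)>0$ at $x$. For large $n$ we get
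$$u(\phi_{t_n}(x_n))>u(x_n)=u(r_i(x_n)),$$
a contradiction.
\end{proof}

\begin{proof}[\textbf{End of the proof of Theorem A}]
Let $G^+$ be the subgroup of orientation-preserving elements of $G$. It has index $2$, so it is finitely generated. Fix $b_0\in G\setminus G^+$, and let $F\subset G^+$ be finite. For each $a\in F$, the element $b_0^{-1}a$ is either a reflection or has no fixed point. In the second case, it is avoided by every map close enough to the identity. By Lemma \ref{refl}, some orientation-preserving homeomorphism $\phi$ avoids $b_0^{-1}a$ for all $a\in F$. Then $b_0\phi$ reverses the orientation and avoids $F$.

By Theorem B, the group $G^+$ is finite. Hence $G$ is finite, and it is conjugate to a subgroup of $O(3)$ by Proposition \ref{kerek}.
\end{proof}

\end{document}
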